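\documentclass[12pt]{amsart}
\usepackage{a4}
\usepackage{amsfonts, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The least common multiple of a quadratic sequence]{A power saving for the least common multiple of a quadratic sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\log \text{l.c.m.}\{f(1),\dots ,f(n)\}= n\log n+B_fn+O(n^{45/46+\eps})$ for every irreducible quadratic polynomial $f\in\Z[x]$. The main step is a discrepancy bound, with the same exponent, for the roots of $f$ modulo primes.
\end{abstract}

\maketitle

\section{Introduction}
For $f\in\Z[x]$ let $L_n(f)=\text{l.c.m.}\{f(1),\dots ,f(n)\}$. When $f$ is linear, the prime number theorem for arithmetic progressions shows that $\log L_n(f)$ is asymptotic to a constant times $n$ \cite{BKS}. For irreducible quadratic $f$, Cilleruelo \cite{C} proved that
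$$\log L_n(f)=n\log n+B_fn+o(n).$$
He suggested that the error should be $O(n^{1/2+\eps})$, and pointed out the difficulty of reaching $O(n^{\theta})$ for any $\theta<1$. The best estimate we know in the literature is due to Ru\'e, \v{S}arka and Zumalac\'arregui \cite{RSZ}. It concerns $f(x)=x^2+1$ and gives the error $O(n/(\log n)^{4/9-\eps})$. We save a power of $n$ for every $f$.

We write $\rho(k)$ for the number of solutions of $f(\nu)\equiv0\pmod k$.

\begin{thm}\label{main}
Let $f(x)=ax^2+bx+c$ be irreducible in $\Z[x]$, with $a>0$. For every $\eps>0$,
$$\log L_n(f)=n\log n+B_fn+O_{f,\eps}(n^{45/46+\eps}),$$
where
\begin{align}\label{B}
B_f=\gamma-1-2\log 2+\log a&+\sum_p\log p\Bigl(\frac1{p-1}-\sum_{j\ge1}\frac{\rho(p^j)}{p^j}\Bigr)\\
&+\frac1{\varphi(q)}\sum_{\substack{1\le r\le q\\(r,q)=1}}\kappa_r\log\Bigl(1+\frac rq\Bigr).\notag
\end{align}
Here $\gamma$ is Euler's constant, $q=a/(a,b)$, $l=b/(a,b)$, and $d$ is the fundamental discriminant attached to $D=b^2-4ac$. The weights are $\kappa_r=1$ if $d\nmid q$ and $\kappa_r=1+\chi_d(lr)$ if $d\mid q$, where $\chi_d=(d/\cdot)$.
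\end{thm}

If $d\nmid q$, then \eqref{B} is the formula of \cite{C}. If $d\mid q$, the weights $\kappa_r$ correct that formula; see \S4.

The proof has two ingredients. The first, which takes up most of the paper, concerns the roots of $f$ modulo primes. Their equidistribution is due to Duke, Friedlander and Iwaniec \cite{DFI} and T\'oth \cite{T}. For $D<0$, Homma \cite{Hom} saved a factor $(\log x)^{8/9-\eps}$ in the discrepancy. Let $\psi(t)=\{t\}-1/2$.

\begin{thm}\label{roots}
Let $f\in\Z[x]$ be an irreducible quadratic polynomial and $S$ an arithmetic progression. Uniformly for $2\le t\le x$, $\xi\in\mathbb R$ and $|\eta|\le x$,
$$\sum_{\substack{p\le t\\ p\in S}}\log p\sum_{\substack{0\le\nu<p\\ p\mid f(\nu)}}\psi\Bigl(\xi+\frac{\eta-\nu}p\Bigr)\ll_{f,S,\eps}x^{45/46+\eps}.$$
\end{thm}

The case $\eta=0$ shows that the fractions $\nu/p$ with $p\le x$ have discrepancy $O(x^{-1/46+\eps})$.

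The known estimates for linear and bilinear sums of roots (\cite{DFI,T}, see also \cite{N,GM}) allow a factor of the modulus up to $x^{1/2-\eps}$ and $x^{1/3-\eps}$ respectively. This is just enough for equidistribution. For bounded frequencies, lemmas \ref{burgess} and \ref{long} below extend these limits to $x^{4/7-\eps}$ and $x^{1/2-\eps}$. Both start from a Farey dissection which factors a root into a quadratic form and a small unimodular matrix. The first then uses H\"older's inequality and Weil's bound, in the manner of Burgess \cite{Bu}. The second plays an eigenvalue count against a multiplicity, a principle familiar from Sarnak and Xue \cite{SX}. The count comes from absorbing the sum over the modulus by the divisor bound, as Grimmelt and Merikoski \cite{GM} do for automorphic kernels. No spectral theory of automorphic forms is needed, and the sign of $D$ plays no role.

The second ingredient is quoted from a recent preprint.

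\begin{thm}[OpenAI {\cite[Theorem 1.1]{O}}]\label{qrh}
No Dirichlet $L$-function, $\zeta(s)$ included, has a zero with $\operatorname{Re}s>7/8$.
\end{thm}

It enters only in \S\ref{end}, to count primes in fixed progressions, and the half-plane $\operatorname{Re}s>45/46$ would suffice. Theorem \ref{roots} does not depend on it. With the Vinogradov--Korobov region in its place, our proof gives theorem \ref{main} with the error $O\bigl(n\exp(-c_f(\log n)^{3/5}(\log\log n)^{-1/5})\bigr)$ for some $c_f>0$.

\section{Proof of theorem \ref{main}}
In this section we assume theorem \ref{roots}, which is proved in \S3. Implied constants may depend on $f$ and $\eps$, and $n$ is large.

\subsection{Preliminaries}
By Hensel's lemma, $\rho(p^j)=1+\chi_d(p)$ for $p\nmid2aD$, and $\rho(p^j)\ll1$ for all $p$. In particular $\rho(k)\ll k^\eps$.

As in \cite{C}, we compare $L_n(f)$ with $P_n=\prod_{i\le n}|f(i)|$. Stirling's formula gives
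\begin{equation}\label{P}
\log P_n=2n\log n+(\log a-2)n+O(\log n).
\end{equation}
Let $N_k$ be the number of $1\le i\le n$ with $k\mid f(i)$, and put $t_+=\max(t,0)$. Then
\begin{equation}\label{PL}
\log P_n-\log L_n(f)=\sum_k\Lambda(k)(N_k-1)_+.
\end{equation}

\subsection{Large primes, special primes and prime powers}
Put $C_0=2a+|b|$. Let $k$ be a power of a prime $p\nmid2aD$, and suppose that $k$ divides $f(i)$ and $f(i')$ with $1\le i<i'\le n$. Then $k\mid(i'-i)(a(i+i')+b)$. If $p$ divided both factors, it would divide $2ai+b$ and hence $D$. So $k$ divides one factor. The second factor can vanish only for bounded $i$, and then $k$ is bounded. In all cases $k\le C_0n$.

For every prime power we have $(N_k-1)_+=n\rho(k)/k+O(1)$, and $N_k=0$ unless $k\ll n^2$. Therefore the primes dividing $2aD$ and the proper prime powers contribute
\begin{equation}\label{powers}
n\sideset{}{'}\sum_{k\le n}\frac{\Lambda(k)\rho(k)}k+O(\sqrt n)
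\end{equation}
to \eqref{PL}, where the sum runs over these $k$.

\subsection{The remaining primes}
For $p\nmid2aD$ define $r_p\in[1,q]$ by $r_pp\equiv l\pmod q$. For $0<s\le1$ put
$$\Phi_s(u)=\Bigl(u-\frac s2\Bigr)_+-(u-s)_++\Bigl(u-\frac{1+s}2\Bigr)_+.$$
Thus $\Phi_s(u)=u-1/2$ for $u\ge1$, and $\Phi_{r_p/q}(n/p)=0$ for $p>C_0n$.

\begin{lem}\label{medium}
We have
$$\sum_{p\nmid2aD}(N_p-1)_+\log p=\sum_{p\nmid2aD}\rho(p)\Phi_{r_p/q}\Bigl(\frac np\Bigr)\log p+O(n^{45/46+\eps}).$$
\end{lem}

\begin{proof}
Let $\mathcal Z_p=\{i\in\Z:\ p\mid f(i)\}$. For $t_1\le t_2$,
\begin{equation}\label{count}
|\mathcal Z_p\cap(t_1,t_2]|=\rho(p)\frac{t_2-t_1}p+\sum_{\substack{0\le\nu<p\\p\mid f(\nu)}}\Bigl(\psi\Bigl(\frac{t_1-\nu}p\Bigr)-\psi\Bigl(\frac{t_2-\nu}p\Bigr)\Bigr).
\end{equation}
If $p\le n$ then $(N_p-1)_+=N_p-\rho(p)/2$. For these primes we apply \eqref{count} with $t_1=0$, $t_2=n$, and then theorem \ref{roots}.

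Now let $n<p\le C_0n$ with $\rho(p)=2$, and put $s=r_p/q$. The integer $sp-l/q$ is congruent modulo $p$ to $-b/a$, the sum of the two roots. Hence $\mathcal Z_p$ is symmetric about each point
$$m_j=\tfrac12\bigl((s+j)p-l/q\bigr),\qquad j\in\Z.$$
The roots are distinct, so no $m_j$ lies in $\mathcal Z_p$, and each interval $(m_j,m_{j+1})$ contains exactly one element of $\mathcal Z_p$. The pairs of consecutive elements of $\mathcal Z_p$ are thus indexed by their midpoints $m_j$. Since $(N_p-1)_+$ counts the pairs contained in $[1,n]$,
$$(N_p-1)_+=\sum_{|j|\le2}|\mathcal Z_p\cap(m_j,m_j+w_j]|,\qquad w_j=\min\Bigl(\frac p2,\,m_j-1,\,n-m_j\Bigr)_+.$$
Fix the class of $p$ modulo $q$. We can split $(n,C_0n]$ into $O(1)$ intervals, on each of which $m_j$ and $m_j+w_j$ have the form $\xi p+\eta$ with constants $\xi$ and $\eta\ll n$. By \eqref{count} and theorem \ref{roots} we may replace $(N_p-1)_+$ by $\rho(p)\sum_jw_j/p$. Finally, with $u=n/p<1$,
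$$\sum_j\frac{w_j}p=\min\Bigl(\frac s2,u-\frac s2\Bigr)_++\Bigl(u-\frac{1+s}2\Bigr)_++O\Bigl(\frac1p\Bigr)=\Phi_s(u)+O\Bigl(\frac1p\Bigr).$$
\end{proof}

\subsection{End of the proof}\label{end}
Let $\Psi_s(t)=-1/2$ for $0<t\le1$ and $\Psi_s(t)=\Phi_s(1/t)$ for $t>1$. From \eqref{PL}, \eqref{powers} and lemma \ref{medium},
\begin{equation}\label{explicit}
\log\frac{P_n}{L_n(f)}=n\sum_{k\le n}\frac{\Lambda(k)\rho(k)}k+\sum_{p\nmid2aD}\rho(p)\Psi_{r_p/q}\Bigl(\frac pn\Bigr)\log p+O(n^{45/46+\eps}).
\end{equation}

By theorem \ref{qrh} and the explicit formula, the prime number theorem holds in every fixed progression with error $O(t^{7/8+\eps})$. The character $\chi_d$ induces a character modulo $q$ exactly when $d\mid q$. Hence, for $(r,q)=1$,
$$\sum_{\substack{p\le t,\ p\nmid 2aD\\ r_p=r}}\rho(p)\log p=\frac{\kappa_r}{\varphi(q)}\,t+O(t^{7/8+\eps}),$$
and $\sum_r\kappa_r=\varphi(q)$. The function $\Psi_s$ has bounded support and bounded variation. Since $\int_1^\infty(1/t-z)_+\,dt=z-1-\log z$ for $0<z\le1$, we have
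$$\int_0^\infty\Psi_s(t)\,dt=2\log2-1-\log(1+s).$$
By partial summation, the second sum in \eqref{explicit} equals
$$n\Bigl(2\log2-1-\frac1{\varphi(q)}\sum_{r}\kappa_r\log\Bigl(1+\frac rq\Bigr)\Bigr)+O(n^{7/8+\eps}).$$
In the same way, writing $\rho=1+(\rho-1)$,
$$\sum_{k\le n}\frac{\Lambda(k)\rho(k)}k=\log n-\gamma+\sum_p\log p\Bigl(\sum_{j\ge1}\frac{\rho(p^j)}{p^j}-\frac1{p-1}\Bigr)+O(n^{-1/8+\eps}).$$
Inserting these two estimates and \eqref{P} in \eqref{explicit} proves theorem \ref{main}.

\section{Proof of theorem \ref{roots}}

\subsection{Preliminaries}
We may assume that $a>0$ and that $x$ is large. Let $q_0$ be the modulus of $S$; implied constants may now depend on it too. In this section $n$ is a summation variable. We write $e(t)=e^{2\pi it}$, $m\sim M$ for $M\le m<2M$, and $A\lesssim B$ if $A\ll_\eps x^\eps B$ for all $\eps>0$. Put
$$X=x^{1/46},\qquad \rho_h(k)=\sum_{\substack{\nu\bmod k\\ k\mid f(\nu)}}e\Bigl(\frac{h\nu}k\Bigr).$$

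We replace the sum over primes by a sum over $k$ with weight $\Lambda(k)$, and discard $k<X^{45}$. This costs $O(X^{45})$. The remaining range is split into intervals $I\subset[K,2K)$, where $K=X^{45}E$ and $1\le E\le X$.

By Vaaler's approximation \cite{V}, for each integer $J\ge1$ there are $a_h\ll1/|h|$ and $b_h\ll1/J$ such that
$$\Bigl|\psi(t)-\sum_{0<|h|\le J}a_he(ht)\Bigr|\le\sum_{|h|\le J}b_he(ht).$$
We take $J=\lfloor E\rfloor$. The term $b_0$ contributes $O(K/E)$. So it suffices to prove that
\begin{equation}\label{goal}
\frac1H\sum_{h\sim H}\gamma_h\sum_{k\in I\cap S}\Lambda(k)\rho_h(k)e\Bigl(\frac{h\eta}k\Bigr)\lesssim\frac KE
\end{equation}
for $1\le H\le E$, $|\gamma_h|\le1$ and $|\eta|\le x$. The function $e(h\eta/k)$ has variation $O(V)$ on $k\asymp K$, where
$$V=Hx/K=HX/E,\qquad H\le V\le X.$$

We shall decompose \eqref{goal} into sums
$$\B=\frac1H\sum_{h\sim H}\gamma_h\sum_{n\sim N}\beta_n\sum_{\substack{m\sim M,\ mn\in I\\ m\equiv r_0\ (\mathrm{mod}\ q_0)}}\alpha_m\,\rho_h(mn)\,e\Bigl(\frac{h\eta}{mn}\Bigr),$$
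where always $|\alpha_m|,|\beta_n|\le1$, $MN\asymp K$, $N\ge1$ and $M\ge X^{20}$. We call $\B$ \emph{linear} if $\alpha$ is the indicator function of an interval.

By a \emph{root} we mean a pair $(m,\nu\bmod m)$ with $m\equiv r_0\pmod{q_0}$ and $m\mid f(\nu)$. We have $\rho_h(mn)=\sum_\nu\sigma_{h,n}(m,\nu)$, the sum being over the roots with modulus $m$, where
$$\sigma_{h,n}(m,\nu)=\sum_{\substack{t\bmod n\\ mn\mid f(\nu+mt)}}e\Bigl(\frac{ht}n+\frac{h\nu}{mn}\Bigr)\lesssim1.$$

\subsection{A factorization of the roots}
Let $\G$ be the set of forms $G(y)=G_1y_1^2+G_2y_1y_2+G_3y_2^2$ of discriminant $D$ with nonnegative integer coefficients. As $D$ is not a square, $G_1,G_3\ge1$. Let $\PP_n$ be the projective line over $\Z/n\Z$.

\begin{lem}\label{forms}
Let $1\le Z\ll x$.
\begin{enumerate}
\item[i)] The number of $G\in\G$ with $G_2\le Z$ is $\lesssim Z$.
\item[ii)] Each $G\in\G$ has $O(n^\eps)$ zeros in $\PP_n$.
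\item[iii)] If $G\ne G'$ are two of the forms in i), the number of pairs $(n,y)$ with $n\ge1$, $y\in\PP_n$ and $G(y)\equiv G'(y)\equiv0\pmod n$ is $\lesssim1$.
\end{enumerate}
\end{lem}

\begin{proof}
i) Apply the divisor bound to $4G_1G_3=G_2^2-D$.

ii) Hensel's lemma gives at most two zeros modulo $p^j$ if $p\nmid D$. It gives $O_D(1)$ zeros if $p\mid D$, because at a zero $(t:1)$ or $(1:t)$ the square of the derivative in $t$ is congruent to $D$.

iii) The two forms are irreducible and not proportional. Their resultant is therefore a nonzero integer of size $x^{O(1)}$, and $n$ divides it. Now use ii).
\end{proof}

Let $R\ge2$ be an integer. For each sign $\iota=\pm1$ and each pair of coprime positive integers with
$$v<v'\le R<v+v',$$
choose $u,u'$ with $u'v-uv'=\iota$. Let $\M$ be the set of the resulting matrices $g=\bigl(\begin{smallmatrix}u'&-u\\v'&-v\end{smallmatrix}\bigr)$. Note that $v'>R/2$, and that each $v$ occurs at most $2v$ times. For $y\in\PP_n$ with $v'y_1-vy_2$ invertible we put
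$$gy=\frac{u'y_1-uy_2}{v'y_1-vy_2}\in\Z/n\Z,\qquad \phi_{h,g}(n,y)=e\Bigl(\frac{h\cdot gy}n-\frac{hu}{vn}\Bigr).$$
For other $y$ we put $\phi_{h,g}(n,y)=0$. The value of $\phi_{h,g}$ is unchanged when $(u,u')$ is replaced by $(u+v,u'+v')$. Let $Q=2aq_0$.

\begin{lem}\label{farey}
There is a function $\delta:\G\times\M\to\{0,1\}$, depending only on $\iota$ and on $G,v,v'$ modulo $Q$, with the following property. The roots $(m,\nu)$ with $m\ge|D|R^2$ are in bijection with the pairs $(G,g)$ such that $\delta(G,g)=1$ and $G(v,v')\ge a|D|R^2$. Under this bijection $am=G(v,v')$ and
\begin{equation}\label{sigma}
\sigma_{h,n}(m,\nu)=\sum_{\substack{y\in\PP_n\\ G(y)\equiv0}}\phi_{h,g}(n,y)+O\Bigl(\frac{|h|n^\eps}{nvR}\Bigr).
\end{equation}
\end{lem}

\begin{proof}
To $m$ and an integer $\nu$ with $m\mid f(\nu)$ attach the form
$$F(y)=Ay_1^2+By_1y_2+\frac{f(\nu)}my_2^2,\qquad A=am,\quad B=2a\nu+b.$$
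Then $F(t,1)=f(\nu+mt)/m$. The forms which arise from roots are exactly the integral forms of discriminant $D$ with $A>0$ and
\begin{equation}\label{cong}
A\equiv ar_0\pmod{aq_0},\qquad B\equiv b\pmod{2a}.
\end{equation}
With $\zeta=-B/(2A)$ we have $F(y)=A(y_1-\zeta y_2)^2-Dy_2^2/(4A)$.

Assume $m\ge|D|R^2$. Then $\zeta$ is not a fraction $u/v$ with $v\le R$, for otherwise $0<|F(u,v)|<1$. Replacing $\nu$ by $\nu+m$ lowers $\zeta$ by $1$, and $\M$ parametrizes the Farey intervals of order $R$ modulo $1$. So there is a unique choice of $\nu$ in its class and of $g\in\M$ for which $\zeta$ lies between $u/v$ and $u'/v'$.

Put $z_1=u'-\zeta v'$ and $z_2=\zeta v-u$. The last condition says that $z_1z_2>0$. The form
$$G(y)=F(u'y_1-uy_2,v'y_1-vy_2)=A(z_1y_1+z_2y_2)^2-\frac D{4A}(v'y_1-vy_2)^2$$
has integer coefficients which are at least $-1/2$. Hence $G\in\G$. Also $G(v,v')=A$, since $z_1v+z_2v'=\iota$.

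Conversely, given $(G,g)\in\G\times\M$, let $F=G\circ g^{-1}$. Its first coefficient is $A=G(v,v')>0$. The partial derivatives of $G$ at $(v,v')$ are positive and equal to $2A\iota z_1$ and $2A\iota z_2$, so $z_1z_2>0$. We obtain the bijection by setting $\delta(G,g)=1$ exactly when $F$ satisfies \eqref{cong}. This condition depends only on $\iota$ and on $G$ and $g$ modulo $Q$. It is unchanged when $(v,v')$ is added to $(u,u')$, which replaces $B$ by $B-2A$. So $\delta$ has the stated periodicity.

Finally, $y\mapsto gy$ is a bijection from the zeros of $G$ in $\PP_n$ with $v'y_1-vy_2$ invertible to the solutions of $F(t,1)\equiv0\pmod n$. Since
$$\Bigl|\frac\nu m+\frac uv\Bigr|\le\frac1{vv'}+\frac{|b|}m\ll\frac1{vR},$$
we get \eqref{sigma}.
\end{proof}

Suppose that $M\ge|D|R^2$. If $m\sim M$ then $G_2\le am/(vv')\le4aM/(vR)$. By lemma \ref{forms} i), the errors in \eqref{sigma} can be summed over the roots using
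\begin{equation}\label{err}
\sum_{m\sim M}\sum_\nu\frac1{vR}\lesssim\sum_{v\le R}v\cdot\frac M{vR}\cdot\frac1{vR}\lesssim\frac M{R^2}.
\end{equation}
We split $\M$ into $O(\log x)$ \emph{blocks} $\M_C$, on each of which $\iota$ is fixed and $v\sim C$, with $1\le C\le R$. Only the forms in $\G_C=\{G\in\G:\ G_2\le4aZ\}$, where $Z=M/(CR)$, occur with such a block. We have
\begin{equation}\label{sizes}
|\M_C|\ll C^2,\qquad |\G_C|\lesssim Z=\frac M{CR}.
\end{equation}

\begin{lem}\label{weil}
Let $j\le4$, let $g_1,\dots,g_j$ lie in one block, and let $h_1,\dots,h_j\ll x$ be integers. If $\sum_{i:\,g_i=g}h_i\ne0$ for some $g$, then
$$\sum_{n\sim N}\Bigl|\sum_{y\in\PP_n}\prod_{i\le j}\phi_{h_i,g_i}(n,y)\Bigr|\lesssim N^{3/2}.$$
\end{lem}

\begin{proof}
Let $\Delta$ be the product of this nonzero sum and of the determinants $v_iv_k'-v_kv_i'$ with $g_i\ne g_k$. Then $0<|\Delta|\le x^{O(1)}$. Up to a factor of modulus one, the inner sum is a product of similar sums modulo the prime powers exactly dividing $n$, in which all the $h_i$ are multiplied by a common unit.

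If $p\nmid\Delta$, the rational function $\sum_ih_i\cdot g_iy$ on $\PP_p$ has a simple pole and degree at most $4$. The sum modulo $p$ is then $O(\sqrt p)$, by Weil's bound for nonconstant rational functions (see \cite{MM}). We estimate the other factors trivially. Write $n=n_1n_2$ with $n_1$ squarefree, $n_2$ squarefull and $(n_1,n_2)=1$. The total is
$$\lesssim N^{1/2}\sum_{n_2\le2N}n_2^{1/2}\sum_{n_1\le2N/n_2}(n_1,\Delta)^{1/2}\lesssim N^{3/2}\sum_{n_2\le2N}n_2^{-1/2}\lesssim N^{3/2}.$$
\end{proof}

\subsection{Sums with a small factor}
For small $N$ it is enough to use Hooley's reduction to Kloosterman sums \cite{H}.

\begin{lem}\label{hooley}
Let $n_1,n_2\le x$ and $|h_1|,|h_2|\le2H$, with $\Delta=h_1n_2-h_2n_1\ne0$. For every interval $J\subset[M,2M)$, the sum over the roots with $m\in J$ satisfies
$$\sum_{m\in J}\sum_\nu\sigma_{h_1,n_1}(m,\nu)\overline{\sigma_{h_2,n_2}(m,\nu)}\lesssim M^{3/4}(n_1n_2)^{1/2}.$$
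\end{lem}

\begin{proof}
Apply lemma \ref{farey} with $R=\lfloor(M/|D|)^{1/2}\rfloor$. By \eqref{err} the errors contribute $\lesssim H$, which is acceptable. Fix $\iota$, $v$, $G$, and zeros $y\in\PP_{n_1}$, $y'\in\PP_{n_2}$ of $G$. We must sum
$$\Theta=\delta(G,g)\,\phi_{h_1,g}(n_1,y)\,\overline{\phi_{h_2,g}(n_2,y')}$$
over the integers $v'$ coprime to $v$ in an interval of length at most $v$.

Put $Q_1=Qn_1n_2$. Write $v=v_0v_1$, where $(v_1,Q_1)=1$ and every prime factor of $v_0$ divides $Q_1$. We split the factor $e(-\Delta u/(vn_1n_2))$ of $\Theta$ into parts with denominators $v_1$ and $v_0n_1n_2$. As $uv'\equiv-\iota\pmod v$, this gives
$$\Theta=e\Bigl(\frac{\iota\Delta\,(v_0n_1n_2v')^{-1}}{v_1}\Bigr)\Theta_0,$$
with the inverse taken modulo $v_1$. Here $\Theta_0$ depends only on $u$ and $v'$ modulo $v_0Q_1$, because these determine $u'=(\iota+uv')/v$ modulo $Q_1$. It is also invariant under $u\mapsto u+v$. Hence it depends on $u$ only modulo $v_0$, and that class is determined by $v'$.

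Thus $\Theta_0$, extended by zero when $(v',v_0)>1$, is a bounded function of $v'$ with period $v_0Q_1$. By Parseval's identity, the absolute values of its Fourier coefficients have sum at most $(v_0Q_1)^{1/2}$. We expand $\Theta_0$, cut the range of $v'$ into $O(v_0)$ intervals of length at most $v_1$, and complete the sums. Weil's bound $|S(i,j;v_1)|\le\tau(v_1)(i,j,v_1)^{1/2}v_1^{1/2}$ for Kloosterman sums \cite[Corollary 11.12]{IK} gives
$$\sum_{v'}\Theta\lesssim v_0\,(vQ_1)^{1/2}(\Delta,v_1)^{1/2}.$$
For each $v$ there are $\lesssim M/(vR)$ choices of $(G,y,y')$. By Rankin's trick there are $\lesssim1$ values of $v_0$. The total is therefore
$$\lesssim\frac{MQ_1^{1/2}}R\sum_{v_0}v_0^{1/2}\sum_{v_1\le R/v_0}\frac{(\Delta,v_1)^{1/2}}{v_1^{1/2}}\lesssim\frac{MQ_1^{1/2}}{R^{1/2}}.$$
\end{proof}

\begin{lem}\label{short}
\begin{enumerate}
\item[i)] If $\B$ is linear then $\B\lesssim KVN^{1/2}M^{-1/4}$.
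\item[ii)] In general, $|\B|^2\lesssim K^2\bigl((HN)^{-1}+VNM^{-1/4}\bigr)$.
\end{enumerate}
\end{lem}

\begin{proof}
For i), use partial summation and lemma \ref{hooley} with $h_2=0$, $n_2=1$.

For ii), apply Cauchy's inequality to the sum over the roots $(m,\nu)$, keeping $h$ and $n$ inside (compare \cite{DFI,GM}). There are $\lesssim HN$ quadruples with $h_1n_2=h_2n_1$, and we bound their terms trivially. For the others, $m$ runs over an interval, and we use partial summation and lemma \ref{hooley}. Thus
$$|\B|^2\lesssim\frac M{H^2}\bigl(HN\cdot M+H^2N^2\cdot VM^{3/4}N\bigr).$$
\end{proof}

\subsection{Bilinear sums with a large factor}
Let $\Omega=\{(n,y):\ n\sim N,\ y\in\PP_n\}$, so that $|\Omega|\lesssim N^2$.

\begin{lem}\label{long}
If $X^2\le N\le M$ then $\B\lesssim KV^{1/2}\bigl((N/M)^{1/6}+N^{-1/4}\bigr)$.
\end{lem}

\begin{proof}
We first separate $m$ and $n$ by Fourier inversion in $\log k$, where $k=mn$. On the integers, the indicator function of $I$ can be written as $\int\omega(t)k^{it}dt$ with $\int|\omega|\ll\log x$; one interpolates it linearly. After multiplication by a smooth cutoff to $k\asymp K$, the function $e(h\eta/k)$ has such a representation with $\int(V^2+t^2)|\omega(t)|^2dt\ll V^2$, by Plancherel's theorem. Hence $\int|\omega|\ll V^{1/2}$ in that case. It is therefore enough to show that, for fixed $h\sim H$ and arbitrary bounded coefficients,
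\begin{equation}\label{bil}
\sum_{m,\nu}\sum_{n}\alpha_m\beta_n\sigma_{h,n}(m,\nu)\lesssim K\bigl((N/M)^{1/6}+N^{-1/4}\bigr).
\end{equation}

Apply lemma \ref{farey} with $R=1+\lceil(M/N)^{1/3}\rceil$. The errors contribute $\lesssim HM\ll KN^{-1/2}$. For a block $\M_C$, define a matrix $\mathbf A$ indexed by $\G_C\times\Omega$ and a matrix $\mathbf F$ indexed by $\Omega\times\M_C$ by
$$\mathbf A_{G,(n,y)}=\mathbf 1_{G(y)\equiv0\ (\mathrm{mod}\ n)},\qquad \mathbf F_{(n,y),g}=\beta_n\phi_{h,g}(n,y).$$
The contribution $\Sigma_C$ of the block to \eqref{bil} is a sum of the entries of $\mathbf A\mathbf F$ with bounded coefficients. Writing $\|\cdot\|$ for the Hilbert--Schmidt norm, we get $|\Sigma_C|^2\lesssim C^2Z\|\mathbf A\mathbf F\|^2$ from \eqref{sizes}.

By lemma \ref{forms}, the diagonal entries of $\mathbf A\mathbf A^*$ are at most some $N'\lesssim N$, and the other entries are $\lesssim1$. By Weyl's inequality, the eigenvalues $\lambda_j$ of $\mathbf A\mathbf A^*$ satisfy $\lambda_j\le N'+\lambda_j'$, where the $\lambda_j'$ are the eigenvalues of its off-diagonal part. Thus $\sum_j\lambda_j'^2\lesssim Z^2$.

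Take orthonormal eigenvectors $\mathbf e_j$ of $\mathbf A^*\mathbf A$ for the nonzero $\lambda_j$, and put $\mu_j=\langle\mathbf F\mathbf F^*\mathbf e_j,\mathbf e_j\rangle\ge0$. Then $\sum\mu_j\le\|\mathbf F\|^2$ and $\sum\mu_j^2\le\|\mathbf F\mathbf F^*\|^2=\|\mathbf F^*\mathbf F\|^2$. Therefore
$$\|\mathbf A\mathbf F\|^2=\sum_j\lambda_j\mu_j\lesssim N\|\mathbf F\|^2+Z\|\mathbf F^*\mathbf F\|.$$
The diagonal entries of $\mathbf F^*\mathbf F$ are $\lesssim N^2$, and the others are $\lesssim N^{3/2}$ by lemma \ref{weil}. As $Z=M/(CR)$ and $C\le R$, we conclude that
$$|\Sigma_C|^2\lesssim C^2Z\bigl(C^2N^3+ZCN^2+ZC^2N^{3/2}\bigr)\le M^2N^2\Bigl(\frac{R^2N}M+\frac1R+\frac1{N^{1/2}}\Bigr).$$
With our choice of $R$ this proves \eqref{bil}.
\end{proof}

\subsection{Linear sums with a large factor}
This estimate determines the final exponent, so the factor $e(h\eta/mn)$ and the sharp cutoff need more care here.

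\begin{lem}\label{burgess}
Let $\B$ be linear, and let $R\ge2$ be an integer with $V\le R\le M^{1/4}$. Then $\B\lesssim K(\Xi^{1/4}+R^{-1})$, where
$$\Xi=\frac{V^2N}M\Bigl(\frac1{H^2R^2}+\frac{R^2}{HN^{1/2}}\Bigr)+\frac{V^2}{H^2R^3}+\frac{V^2}{HN^{1/2}}.$$
\end{lem}

\begin{proof}
\emph{The weights.} For each $n$, the weight attached to $m$ is $w(M/m)e(hY_nM/m)$. Here $w$ is the indicator function of a subinterval of $[1/2,1]$ depending on $n$, and $Y_n=\eta/(Mn)$. Put $Y=|\eta|/K$. Then $|Y_n|\asymp Y$ and $H\max(1,Y)\le V$.

Convolve $w$ with a smooth bump function of mass one supported in $[-\frac1{8T},\frac1{8T}]$, for each power of two $T\le R$, and take successive differences. We obtain functions $w_T$ with $w_T^{(j)}\ll_jT^j$, supported in $[3/8,9/8]$ and within $O(1/T)$ of the two endpoints of the interval. Their sum is bounded, and equals $w$ except within $O(1/R)$ of these endpoints.

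We apply lemma \ref{farey} and put $\tilde m=(v\sqrt{G_1}+v'\sqrt{G_3})^2/a$. Since $|G_2-2\sqrt{G_1G_3}|\le|D|^{1/2}$, we have $\tilde m=m+O(R^2)$. We replace the weight by
$$\sum_Tw_T(M/\tilde m)\,e(hY_nM/\tilde m).$$
For each $n$, this changes it by $O(1)$ at $\lesssim M/R$ roots, and by $O(VR^2/M)=O(1/R)$ at the other roots with $m\asymp M$. Together with \eqref{err}, the total error in $\B$ is $\lesssim K/R$.

Fix $T$, a block $\M_C$, and the class of $G$ modulo $Q$, so that $\delta(G,g)=\delta(g)$. Let $\B'$ be the corresponding part of $\B$. There are $O(\log^2x)$ parts. We can write
$$\frac M{\tilde m}=s\lambda_g(\tau),\qquad \lambda_g(\tau)=\Bigl(\tau\frac vC+(1-\tau)\frac{v'}R\Bigr)^{-2}\in[1/4,4],$$
where
$$\tau=\frac{C\sqrt{G_1}}{C\sqrt{G_1}+R\sqrt{G_3}},\qquad s=\frac{aM}{(C\sqrt{G_1}+R\sqrt{G_3})^2}$$
depend only on $G$. The weight vanishes unless $(s,\tau)\in\mathcal R=[1/16,8]\times[0,1]$. For $(n,y)\in\Omega$ put
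$$\mathcal S_{n,y}(s,\tau)=\sum_{h\sim H}\sum_{g\in\M_C}\gamma_h\delta(g)\,w_T(s\lambda_g(\tau))\,e(hY_ns\lambda_g(\tau))\,\phi_{h,g}(n,y),$$
and let $r(n,y)$ be the number of $G\in\G_C$ with $G(y)\equiv0\pmod n$. Then
$$H|\B'|\le\sum_\Omega r(n,y)\sup_{\mathcal R}|\mathcal S_{n,y}|.$$
Lemma \ref{forms} gives $\sum r\lesssim NZ$ and $\sum r^2\lesssim NZ+Z^2$. By H\"older's inequality,
\begin{equation}\label{holder}
H^4|\B'|^4\lesssim N^2Z^3(N+Z)\sum_\Omega\sup_{\mathcal R}|\mathcal S_{n,y}|^4.
\end{equation}

\emph{The fourth moment.} We claim that
\begin{equation}\label{fourth}
\sum_\Omega\sup_{\mathcal R}|\mathcal S_{n,y}|^4\lesssim V^2C^3R\,\bigl(H^2N^2+H^3C^4N^{3/2}\bigr).
\end{equation}
Put $U=T+HY$. The fundamental theorem of calculus on squares of side $1/U$, followed by H\"older's inequality, gives
$$\sup_{\mathcal R}|\mathcal S_{n,y}|^4\ll U^2\sum_{0\le i,j\le1}\iint_{\mathcal R}\bigl|U^{-i-j}\partial_s^i\partial_\tau^j\mathcal S_{n,y}\bigr|^4\,ds\,d\tau.$$
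Each normalized derivative has the same shape as $\mathcal S_{n,y}$, with $w_T(s\lambda_g(\tau))$ replaced by another amplitude. This amplitude is $O(1)$, has $s$-derivative $O(T)$, and vanishes unless $s\lambda_g(\tau)$ lies in the support of $w_T$. In particular it has bounded variation in $s$.

Expand the fourth power. Each tuple $(h_i,g_i)_{i\le4}$ gives an integral $\mathcal I$ over $\mathcal R$, independent of $y$, multiplied by
$$\sum_{y\in\PP_n}\phi_{h_1,g_1}\phi_{h_2,g_2}\phi_{-h_3,g_3}\phi_{-h_4,g_4}(n,y).$$
The absolute values of these complete sums, added over $n\sim N$, give $\lesssim N^2$ in all cases. By lemma \ref{weil} they give $\lesssim N^{3/2}$ unless the tuple is \emph{degenerate} in one of two ways:
\begin{itemize}
\item $(h_3,g_3),(h_4,g_4)$ is a permutation of $(h_1,g_1),(h_2,g_2)$;
\item all the $g_i$ are equal and $h_1+h_2=h_3+h_4$.
\end{itemize}
So \eqref{fourth} follows if we find a majorant of $U^2|\mathcal I|$, independent of $n$, whose sum is $\lesssim V^2H^2C^3R$ over the degenerate tuples and $\lesssim V^2H^3C^7R$ over all tuples.

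Suppose first that $T\le HY$, so $U\le2HY$. The phase in $\mathcal I$ is $Y_ns\theta(\tau)$, where $\theta=h_1\lambda_{g_1}+h_2\lambda_{g_2}-h_3\lambda_{g_3}-h_4\lambda_{g_4}$. Integration by parts in $s$ gives
$$U^2|\mathcal I|\ll H^2Y^2\int_0^1\frac{d\tau}{1+Y|\theta(\tau)|}.$$
This is $O(V^2)$, and there are $O(H^2C^4+H^3C^2)=O(H^2C^3R)$ degenerate tuples. As $h_4$ varies, the values of $\theta(\tau)$ are at least $1/4$ apart. The sum of the majorant over $h_4$ is thus $\lesssim H^2(Y^2+Y)\ll V^2$, and its sum over all tuples is $\lesssim V^2H^3C^8$. Both bounds are as required.

Suppose now that $T>HY$, so $U\le2T$. For each $\tau$, the integrand is supported on a set of $s$ of measure $O(1/T)$. It also vanishes unless $\lambda_{g_1}/\lambda_{g_2}$ lies within $O(1/T)$ of a quotient of two endpoints. The derivative of $\lambda_{g_1}/\lambda_{g_2}$ has constant sign and size $\asymp|v_1v_2'-v_2v_1'|/(CR)$. As $T\le R$, it follows that
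$$U^2|\mathcal I|\ll\min\Bigl(R,\frac{CR}{|v_1v_2'-v_2v_1'|}\Bigr).$$
There are $O(C^3)$ choices of $g_1$ and $v_2'$. For each of them, the values of $v_1v_2'-v_2v_1'$ are more than $R/2$ apart, so the sum over $v_2$ is $O(R+C\log x)$. The sum over $g_1,g_2$ is therefore $\lesssim C^3R$. The degenerate tuples contribute $\lesssim H^2C^3R+H^3C^2R$, and all tuples contribute $\lesssim H^4C^7R$. Since $H\le V$, this proves \eqref{fourth}.

\emph{Conclusion.} Insert \eqref{fourth} in \eqref{holder} and use $Z=M/(CR)$ and $1\le C\le R$. We get
$$\frac{|\B'|^4}{M^4N^4}\lesssim V^2\Bigl(\frac NM+\frac1{CR}\Bigr)\Bigl(\frac1{H^2R^2}+\frac{C^4}{HR^2N^{1/2}}\Bigr)\le\Xi.$$
\end{proof}

\subsection{End of the proof}
Put $L=E^2/H$, so that $1\le L\le X^2$, and let $N_0=(KL)^{1/2}$.

\begin{lem}\label{ranges}
We have $\B\lesssim K/E$ if $L\ll N\ll X^{18}$, and also if $\B$ is linear and $N\ll N_0$.
\end{lem}

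\begin{proof}
Recall that $H\le E\le X$, $K=X^{45}E$ and $V=HX/E\le X$.

If $L\ll N\le X^6$, use lemma \ref{short} ii). Here $(HN)^{-1}\ll E^{-2}$ and $VNM^{-1/4}\ll X^{7-39/4}\le E^{-2}$.

If $X^6\le N\ll X^{18}$, use lemma \ref{long}. Here $N/M\ll X^{-9}$, so $\B\lesssim KV^{1/2}X^{-3/2}\le K/E$.

If $\B$ is linear and $N\le X^{10}$, lemma \ref{short} i) gives $\B\lesssim KX^{6-35/4}\le K/E$.

Finally let $\B$ be linear with $X^{10}\le N\ll N_0$. We have $X^{45/2}\le N_0\le X^{24}$ and $M\gg X^{21}$. Take $R=\lfloor N_0^{1/8}H^{-1/4}\rfloor$. Then $X^2\le R\le X^3$, so lemma \ref{burgess} applies. The second term of $\Xi$ is at most $X^{-4}$, and the third is at most $HE^{-2}X^{-3}\le E^{-4}$. As $N/M\asymp N^2/K$, the first is
$$\ll\frac{V^2N_0^{7/4}}{KH^{3/2}}=\frac{V^2L^{7/8}}{K^{1/8}H^{3/2}}=H^{-3/8}E^{-3/8}X^{-29/8}\le E^{-4}.$$
\end{proof}

Heath-Brown's identity \cite{HB} states that, for $k\le2K$,
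$$\Lambda(k)=\sum_{j=1}^3(-1)^{j-1}\binom3j\sum_{\substack{k=k_1\cdots k_{2j}\\k_{j+1},\dots,k_{2j}\le(2K)^{1/3}}}(\log k_1)\,\mu(k_{j+1})\cdots\mu(k_{2j}).$$
We insert it in \eqref{goal}, and restrict each $k_i$ to a range $k_i\sim K_i$ and to a class modulo $q_0$. This produces $O(\log^6x)$ sums, in each of which $\prod K_i\asymp K$.

Suppose that some subproduct of the $K_i$ lies in $[L,X^{18}]$. We group the corresponding variables into $n$ and the others into $m$. The coefficients are $\lesssim1$. After normalizing them we obtain $O(1)$ sums $\B$ with $L\ll N\ll X^{18}$.

Otherwise every $K_i$ is less than $L$ or greater than $X^{18}$. The product of the small ones is at most $L$, since otherwise some subproduct would lie in $[L,L^2]$. At most two are large, because $K\le X^{46}$. The largest therefore has size $\gg(K/L)^{1/2}$, and its variable has coefficient $1$ or $\log$. We call this variable $m$, and remove a logarithm by writing $\log m=\int_1^mdt/t$. This leaves linear sums $\B$ with $N\ll N_0$.

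In both cases $M\ge X^{20}$ and lemma \ref{ranges} applies. This proves \eqref{goal}, and with it theorems \ref{roots} and \ref{main}.

\section{The constant $B_f$}
The formula in the arXiv version of \cite{C} is \eqref{B} with every $\kappa_r$ equal to $1$. Its derivation uses that the primes with $\rho(p)=2$ are equidistributed among the reduced classes modulo $q$. This is true exactly when $d\nmid q$, a condition met by all the polynomials tabulated there.

For an example with $d\mid q$, take $f(x)=9x^2+3x+1$. Here $q=3$, $l=1$ and $d=-3$. Every prime factor of a value of $f$ is $1$ modulo $3$, so only $r_p=1$ occurs. The last term of \eqref{B} is then $\log\frac43$, rather than $\frac12(\log\frac43+\log\frac53)$.

\section{Some remarks about the error term}
We have not reached the bound $O(n^{1/2+\eps})$ suggested in \cite{C}. Our exponent comes from theorem \ref{roots}, so further information on the zeros of $L$-functions would not improve it through this argument.

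The limiting case has bounded $h$ and moduli $k=k_1k_2k_3\asymp x$ with $k_1\asymp x^{1/23}$ and $k_2\asymp k_3\asymp x^{11/23}$. There lemma \ref{short} saves a factor $k_1^{1/2}$ and lemma \ref{burgess} saves $x^{1/32}k_1^{-7/32}$. Both equal $x^{1/46}$. Three factors of size $x^{1/3}$ are no longer an obstacle, since for bounded $h$ lemma \ref{long} saves $x^{1/18}$ on them.

\end{document}
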